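\documentclass[12pt,a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_p}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\Tor}{{\sf Tor}}
\newcommand{\Ext}{{\sf Ext}}
\newcommand{\Hom}{{\sf Hom}}
\newcommand{\pd}{{\sf pd}}
\newcommand{\epi}{\twoheadrightarrow}

\begin{document}

\title[On asphericity of the $H\mathbb Z/p$-localization]
{On asphericity of the $H\mathbb Z/p$-localization of a wedge of circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

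\begin{abstract}
The mod $p$ homology of Bousfield's $H\mathbb Z/p$-localization of a free group
is computed. It is shown that, for every prime $p$, the localization of a wedge
of circles with respect to mod $p$ homology is aspherical. More generally, if the
transfinite lower $p$-central series of a group $\Gamma$ reaches the trivial
subgroup and $H_2(\Gamma,\mathbb Z/p)=0$, then $H_n(\Gamma,\mathbb Z/p)=0$ for
all $n\geq 2$, the group $\Gamma$ is bi-orderable, and centralizers of its
nontrivial elements are abelian. As a consequence, the $H\mathbb Z/p$-length of a
free noncyclic group is a nonzero multiple of $\omega^2$.
\end{abstract}
\maketitle
\noindent MSC2020: 55P60, 20J05, 20F14, 16S34

\section{Introduction}

Let $p$ be a prime and $\F=\Z/p$. A.K. Bousfield \cite{B75} associated with every
space $X$ its localization $X\to X_{H\Z/p}$, the terminal mod $p$ homology
equivalence out of $X$. For a nilpotent space this is the usual $p$-completion.
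For other spaces the homotopy groups of the localization are hard to reach, and
the first case to consider is a wedge of two circles. In this paper we determine
the higher homotopy groups in this case.

The fundamental group of the localization has an algebraic description. A
homomorphism is an {\it $H\Z/p$-map} if it is bijective on $H_1(-,\F)$ and
surjective on $H_2(-,\F)$. A group $L$ is {\it $H\Z/p$-local} if homomorphisms to
$L$ extend uniquely along all such maps. Every group $G$ has an $H\Z/p$-map
$G\to EG$ to a local group, unique up to isomorphism, and
$\pi_1(X_{H\Z/p})=E(\pi_1X)$ for a connected space $X$.

Define the transfinite lower $p$-central series by
$$\gamma_1(G)=G,\qquad
\gamma_{\alpha+1}(G)=[\gamma_\alpha(G),G]\,\gamma_\alpha(G)^p,\qquad
\gamma_\lambda(G)=\bigcap_{\alpha<\lambda}\gamma_\alpha(G),$$
where $\lambda$ is a limit ordinal. We call $G$ {\it transfinitely $p$-nilpotent}
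if some term of this series is trivial. Local groups have this property
\cite[\S 3]{B77}. The quotients $EG/\gamma_\alpha(EG)$ form the localization
tower of $G$, and the least $\alpha$ with $\gamma_\alpha(EG)=1$ is the
{\it $H\Z/p$-length} of $G$.

Let $F$ be a free group of finite rank $\geq2$. The $\omega$th term of its tower
is the free pro-$p$ group $\hat F_p$. The space $K(\hat F_p,1)$ is the
Bousfield--Kan completion of the wedge of circles, but it has the wrong homology
\cite{B92}. In fact, S.O. Ivanov and R. Mikhailov \cite{IM18} showed that
$H_2(\hat F_p,\F)$ is uncountable. So the tower goes on, by transfinitely
repeated central extensions, until the second homology disappears. This process
gives no control of $H_3$ and of higher homology. Any class that is left there
produces higher homotopy groups of the localized wedge of circles. We show that
no class is left.

\medskip
\noindent{\bf Theorem A.} {\it Let $F$ be a free group of any rank. Then
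$H_n(EF,\F)=0$ for $n\geq 2$ and
$$K(F,1)_{H\Z/p}\simeq K(EF,1).$$
More generally, $X_{H\Z/p}$ is aspherical for every connected space $X$ such that
$H_n(X,\F)=0$ for $n\geq2$.}
\medskip

This is a consequence of a statement about groups in which localization does not
appear and no finiteness is assumed.

\medskip
\noindent{\bf Theorem B.} {\it Let $\Gamma$ be a transfinitely $p$-nilpotent
group with $H_2(\Gamma,\F)=0$. Then
\begin{enumerate}
\item $H_n(\Gamma,\F)=0$ for all $n\geq2$;
\item $\Gamma$ is bi-orderable;
\item the centralizer $A$ of any nontrivial element is abelian, coincides with
its normalizer, and $\dim A/pA\leq1$.
\end{enumerate}}
\medskip

In particular, $EF$ is torsion free, although every layer of its tower has
exponent $p$. Theorem B also gives information about the length of the tower.

\medskip
\noindent{\bf Corollary C.} {\it Let $F$ be a free group of rank $\geq2$. The
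centralizer of every nontrivial element of $EF$ is isomorphic to the group $\Z_p$
of $p$-adic integers, and the $H\Z/p$-length of $F$ is a nonzero multiple of
$\omega^2$.}
\medskip

Lengths of localization towers were studied by Ivanov and Mikhailov. For a free
noncyclic group they obtained the lower bound $\omega+2$ with integral
coefficients \cite{IM16}, and later $\omega+\omega$ with coefficients in a
subring of $\Q$ \cite{IM21}. The bound $\omega^\omega$ with integral coefficients
is announced in \cite[\S1.3]{IoM}. With coefficients in $\Z/p$, the result of
\cite{IM18} gives the bound $\omega+1$. The rational version of the asphericity
question is recorded in \cite{Iv}.

The closest earlier work is the paper of Ionin, Ivanov, Kuzminskiy and Mikhailov
\cite{IIKM}. They prove that, in degrees $\geq3$, the homology of a subgroup of a
free pro-$p$ group comes from its abelian subgroups \cite[Theorem C]{IIKM}. They
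also prove that the Vogel localization of a wedge of circles is aspherical
\cite[Corollary E.1]{IIKM}. Like the proof of the parafree conjecture by
Tursunbaev and Ignatev \cite{TI}, these results concern residually nilpotent
groups: the Vogel localization uses only finite complexes, and its fundamental
group embeds in the pronilpotent completion. The subject of Theorem A is the part
of the tower that lies beyond the completion.

The scheme of the proof is as follows. It is enough to consider a countable group
$\Gamma$. By a transfinite iteration of a Magnus type embedding, we construct a
quotient $G=\Gamma/N$ together with a unipotent action of $G$ on a profinite
space $X$. We continue as long as the quotient can be enlarged. The final group
$G$ has many derivations with values in a division ring, and for this reason it
has cohomological dimension at most two relative to its abelian subgroups.
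Suppose that $H_2(G,\F)\neq0$. Using countability, we find a nonzero class in
$H^2(G,\F)$ which dies in the module of locally constant functions on $X$. A
cochain that bounds it defines a new unipotent action and so a larger quotient.
Hence $H_2(G,\F)=0$. This forces $N=1$ and the vanishing of higher homology.

The passage to countable subgroups is the main point. The actions just mentioned
need not extend to the pro-$p$ completion, and so they can detect cohomology
classes which are invisible in all finite $p$-quotients.

In section \ref{division} we collect facts about division rings. In section
\ref{derivations} we prove the bound on relative dimension. Its two basic tools,
Lemmas \ref{tree} and \ref{closure}, are adapted from \cite[\S\S2--3]{IIKM}.
Section \ref{unipotent} deals with unipotent actions on profinite spaces. Section
\ref{main} contains the main construction, and the results stated above are
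deduced in section \ref{localization}.

\section{Division rings and torsion free modules}\label{division}

\subsection{Hughes-free division rings}
Let $k$ be a field and $G$ a locally indicable group. A division ring generated
by $k[G]$ is {\it Hughes-free} if, for every finitely generated subgroup of the
form $K\rtimes\langle t\rangle$ with $t\neq1$, the powers of $t$ are linearly
independent over the division closure of $k[K]$. Such a ring is unique if it
exists \cite{H70}, and we denote it by $\D_k(G)$ or $\D(G)$. For $H\leq G$, the
division closure of $k[H]$ in $\D(G)$ is $\D(H)$. We use the following results.

\begin{enumerate}
\item[(D1)] If $G$ is bi-ordered, then $\D(G)$ is the division closure of $k[G]$
in the Malcev--Neumann ring $k((G))$. The ring $\D(G)$ also exists if $G$ is an
extension of one bi-orderable group by another \cite{H72},
\cite[Theorem 9.2]{Gr}.
\item[(D2)] If $\D(G)$ exists and $G/N$ is finite or abelian, then $\D(N)$ and
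$G$ generate a crossed product $\D(N)*(G/N)$ \cite[Corollary 8.3]{Gr}. Hence
$\D(G)$ is the Ore ring of fractions of this crossed product, and is equal to it
if $G/N$ is finite.
\item[(D3)] Let $N_1\geq N_2\geq\dots$ be normal subgroups of $G$ with trivial
intersection such that all $\D(G/N_j)$ exist. Then $\D(G)$ exists, and the rank
of a matrix over $k[G]$, computed over $\D(G)$, is equal to its rank over
$\D(G/N_j)$ for all large $j$ \cite[Theorem 1.2]{JZ}. Therefore $\D(G)$ embeds in
a nonprincipal ultraproduct of the rings $\D(G/N_j)$.
\item[(D4)] If $G$ is residually poly-$\Z$, then $\D(G)$ is the universal
division ring of fractions of $k[G]$ \cite[Corollary 1.3]{JZ}.
\end{enumerate}
Recall also that every element of $\D(G)$ is an entry of the inverse of some
matrix over $k[G]$ \cite[Ch.~7]{Cohn}.

\subsection{Independence}
Let $R$ be $\F$ or $\Z_p$ and let $k$ be its field of fractions. Elements
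$v_1,\dots,v_n$ of an $R[G]$-module $M$ are called {\it independent over $G$} if
their images in $\D_k(G)\otimes_{R[G]}M$ are linearly independent. We say that
$M$ is {\it torsion free} if the map $M\to\D_k(G)\otimes_{R[G]}M$ is injective.
The map $g\mapsto g^{-1}$ extends to an anti-automorphism of $\D_k(G)$, so these
notions are the same for left and right modules.

Elements are independent as soon as some $R[G]$-linear map sends them to linearly
independent vectors over a division ring containing $\D_k(G)$. Independence over
$G$ implies independence over every subgroup. Conversely, by passing to the
direct limit, it can be checked over finitely generated subgroups. If $W$ is a
normal subgroup of finite index with a transversal $S$, then (D2) gives
\begin{equation}\label{index}
\D(G)=\bigoplus_{s\in S}\D(W)s,\qquad
\D(G)\otimes_{R[G]}M=\D(W)\otimes_{R[W]}M.
\end{equation}
So $M$ is torsion free over $G$ if and only if it is torsion free over $W$, and
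elements $v_i$ are independent over $G$ if and only if the elements $sv_i$,
$s\in S$, are independent over $W$.

\begin{Lemma}\label{limit}
Let $G$ and $N_j$ be as in {\rm(D3)}, and let $M\to M_j$ be $R[G]$-linear maps to
$R[G/N_j]$-modules. If the images of $v_1,\dots,v_n\in M$ are independent over
$G/N_j$ for all large $j$, then $v_1,\dots,v_n$ are independent over $G$.
\end{Lemma}
\begin{proof}
The images in the ultraproduct of the spaces $\D(G/N_j)\otimes_{R[G/N_j]}M_j$ are
linearly independent over the ultraproduct of the rings $\D(G/N_j)$, and this
division ring contains $\D(G)$.
\end{proof}

\subsection{Admissible groups}
For the rest of the paper we fix a prime $\ell\neq p$. For a finitely generated
group $H$ set
$$H_{(0)}=H,\qquad H_{[i]}={\rm Ker}\{H_{(i)}\to H_1(H_{(i)},\Q)\},\qquad
H_{(i+1)}=H_{[i]}H_{(i)}^{\ell}.$$
Following \cite{KS}, we say that $H$ is {\it RFR$\ell$} if $\bigcap H_{(i)}=1$.
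In this case the subgroups $H_{(i)}$ form a RFRS chain in the sense of Agol, and
their indices are powers of $\ell$. The series is functorial, so a finitely
generated subgroup of a product of RFR$\ell$ groups is RFR$\ell$.

Since $H_{[i]}\leq H_{[i-1]}\leq H_{(i)}$, the quotient $Q=H/H_{[i]}$ is
poly-$\Z$. Moreover, $Q_{(j)}=H_{(j)}/H_{[i]}$ for $j\leq i$. In particular,
$Q_{(i)}$ is free abelian and $Q$ is RFR$\ell$.

\begin{Definition}
A group is {\it admissible} if it is bi-orderable and all its finitely generated
subgroups are RFR$\ell$.
\end{Definition}

This class is closed under subgroups and products.

\begin{Lemma}\label{semidirect}
If $G$ is admissible and $P$ is a $\Z[G]$-submodule of a vector space over
$\D_\Q(G)$, then $P\rtimes G$ is admissible.
\end{Lemma}
\begin{proof}
The sign of the leading coefficient defines a $G$-invariant order on $\Q((G))$.
Hence $P$ has a $G$-invariant order, and $P\rtimes G$ is bi-orderable.

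A finitely generated subgroup lies in a group $A\rtimes H$, where $H\leq G$ is
finitely generated and $A$ is a finitely generated $\Z[H]$-module which embeds in
some $\D(H)^n$. Put $Q_i=H/H_{[i]}$. By (D4) there is a specialization
$\mathcal O_i\to\D(Q_i)$. Here $\mathcal O_i\subseteq\D(H)$ is the ring of
entries of inverses of those matrices over $\Q[H]$ which are invertible over
$\D(Q_i)$. By (D3), any nonzero element of $\D(H)$ and its inverse lie in
$\mathcal O_i$ for large $i$. Therefore $A\rtimes H$ embeds in a product of
groups $A_i\rtimes Q_i$, where $A_i\subseteq\D(Q_i)^n$ is a finitely generated
$\Z[Q_i]$-module.

Fix $i$ and write $Q=Q_i$. Right multiplication by a common denominator embeds
$A_i$ in $\Z[Q]^n$. The group $\Z[Q]^n\rtimes Q$ embeds in the product of the
groups $T=\Z[Q/Q_{(j)}]^n\rtimes Q$, $j\geq i$. Each $T$ is RFR$\ell$, because
$T_{(j)}$ lies in the finitely generated free abelian group
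$\Z[Q/Q_{(j)}]^n\times Q_{(j)}$.
\end{proof}

\section{Derivations and relative dimension}\label{derivations}

Throughout this section $\D(G)$ means $\D_\Q(G)$, and $k$ is $\Q$ or $\F$. For a
nonempty $G$-set $X$ we put $\Delta(X)={\rm Ker}\{k[X]\to k\}$. A nonempty
invariant subset $X'\subseteq X$ gives an exact sequence
\begin{equation}\label{subset}
0\to\Delta(X')\to\Delta(X)\to k[X\setminus X']\to0.
\end{equation}
If the action on $X\setminus X'$ is free, then $\Delta(X)$ is the sum of
$\Delta(X')$ and a free module. The {\it singular part} of a $G$-set is the set
of points with nontrivial stabilizer.

A derivation is a map $d$ from $G$ to a $G$-module such that
$d(gh)=d(g)+gd(h)$. It defines the {\it affine action} $g*x=gx+d(g)$. If the
module is a vector space over $\D(G)$, then every $g\neq1$ has exactly one fixed
point, namely $(1-g)^{-1}d(g)$.

\subsection{Actions on trees}
Let $G$ be a finitely generated group for which $\D(G)$ exists. Let $W$ be a
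normal subgroup of $\ell$-power index, $\varphi:W\epi\Z$ an epimorphism with
kernel $K$, and $\varphi(t)=1$. By (D2), every $z\in\D(W)$ has two expansions
into skew Laurent series,
$$z^+\in\D(K)((t)),\qquad z^-\in\D(K)((t^{-1})).$$
We call $z$ {\it integral} if all coefficients of both expansions lie in $\Q[K]$.
Integral elements form a ring, which contains $\Q[W]$ and the elements
$(1-w)^{-1}$ for $w\in W\setminus K$. A vector in $\D(G)^n$ is integral if all
its coordinates in the decomposition \eqref{index} are integral. This does not
depend on the choice of $t$ and of the transversal. Flatness of Ore localization
gives
\begin{equation}\label{tor}
\begin{split}
\Tor_i^{k[G]}(\D_k(G),M)&\cong\Tor_i^{k[W]}(\D_k(W),M)\\
&\cong\D_k(W)\otimes_{\D_k(K)[t^{\pm1}]}\Tor_i^{k[K]}(\D_k(K),M),
\end{split}
\end{equation}
and the second isomorphism holds for every $k[W]$-module $M$.

\begin{Lemma}\label{kielak}
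Let $G\neq1$ be a finitely generated RFR$\ell$ group and $d:G\to\D(G)^n$ a
derivation. Then $W$ and $\varphi$ can be chosen so that $gd(h)$ is integral for
all $g,h\in G$.
\end{Lemma}
\begin{proof}
We use Kielak's theorem \cite[Theorem 5.2 and its proof]{Ki} in the following
form; see also \cite[proof of Theorem 7.1]{OS} and \cite[Lemma 3.2]{TI}. Let
$\Phi$ be a square matrix over $\Q[G]$ which is invertible over $\D(G)$. Then
there are a term $W$ of the given RFRS chain and an epimorphism $\varphi:W\epi\Z$
such that $\Phi$, regarded as a matrix over $\Q[W]$, is invertible over both
Novikov rings $\Q[K]((t))$ and $\Q[K]((t^{-1}))$. This means that $gx$ is
integral for every $g\in G$ and every entry $x$ of $\Phi^{-1}$.

Choose $\Phi$ so that the coordinates of the values of $d$ on a finite generating
set occur among the entries of $\Phi^{-1}$. All values of $d$ are left
$\Q[G]$-combinations of these values.
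\end{proof}

The two-sided truncation in the next proof is taken from \cite[Lemma 2.3]{IIKM}.
Here we make no assumption about stabilizers.

\begin{Lemma}\label{tree}
Let $G,W,K$ be as at the beginning of this subsection, and let
$d:G\to X=\D(G)^n$ be a derivation with integral values. Consider $X$ with the
affine action, and its $W$-invariant subset $X'$ of integral vectors. Then
\begin{enumerate}
\item the stabilizer $W_x$ is a free group for $x\in X\setminus X'$;
\item $\Delta(X')$ is a projective $k[K]$-module;
\item $\pd_{k[G]}\Delta(X)\leq1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write $X=\D(W)^q$. Since $W$ is finitely generated, there is a nonzero
$f\in\D(K)[t]$ such that $d(W)$ lies in the left $\D(K)$-space
$$Z=\{z\in X\mid zf\in\D(K)[t^{\pm1}]^q\}.$$
For $a\geq\deg f$ define a $\D(K)$-linear map $\tau_a:X\to\D(K)[t^{\pm1}]^{2q}$.
Its first component is the part of $z^+$ of degree $\leq a$, and its second
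component is the part of $z^-$ of degree $\geq-a$. If $z\in Z$ and $\tau_az=0$,
then all terms of the polynomial $zf$ have degree both $>a$ and $<\deg f-a$.
Hence $\tau_a$ is injective on $Z$.

The derivation $\tau_ad$ maps $K$ to the free $\Q[K]$-module $Y=\Q[W]^{2q}$. By a
theorem of Dicks and Dunwoody \cite[Example 5.3, Theorem 5.4]{DD}, a free module
with the affine action of a derivation is the vertex set of a $K$-tree with
finite edge stabilizers. Denote this tree by $T_a$. As $K$ is torsion free, it
acts freely on the edges, and so $\Delta(Y)$ is a free $k[K]$-module.

The fixed point $x\in X$ of an element $1\neq u\in K$ lies in $Z$, and $\tau_ax$
is the only fixed point of $u$ in $\D(K)[t^{\pm1}]^{2q}$. So $\tau_a$ identifies
the $K$-set
$$\{x\in X\mid K_x\neq1,\ \tau_ax\in Y\}$$
with the singular part of $Y$.

(1) Let $x\notin X'$. Fixed points of elements of $W\setminus K$ are integral, so
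$W_x=K_x$. For large $a$ we have $\tau_ax\notin Y$, and then $K_x$ acts freely on
$T_a$.

(2) Fix $a$. Let $X''$ be the disjoint union of the singular part of the $K$-set
$X'$ and one free orbit $K$. Then $X''$ embeds in $Y\sqcup K$. By (1), all
stabilizers on the complement are free groups, so the permutation module of the
complement has projective dimension $\leq1$. Now \eqref{subset} shows that
$\Delta(X'')$ is projective. Hence $\Delta(X'\sqcup K)$ and its direct summand
$\Delta(X')$ are projective.

(3) Every $k[W]$-module $M$ has a resolution
$$0\to k[W]\otimes_{k[K]}M\to k[W]\otimes_{k[K]}M\to M\to0.$$
So $\pd_{k[W]}\Delta(X')\leq1$. By (1) and \eqref{subset},
$\pd_{k[W]}\Delta(X)\leq1$. It remains to note that the index of $W$ is
invertible in $k$.
\end{proof}

\subsection{Separated groups}
\begin{Definition}
An admissible group $G$ is {\it separated} if for any noncommuting $a,b\in G$
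there is a derivation $d$ from $G$ to a vector space over $\D(G)$ such that
$d(a)$ and $d(b)$ are linearly independent.
\end{Definition}

Subgroups of separated groups are separated. Let $I(G)$ be the augmentation ideal
of $\Q[G]$ and
$$V_G=\D(G)\otimes_{\Q[G]}I(G),\qquad d_G(g)=1\otimes(g-1)$$
the universal derivation. Let $G\neq1$ be separated. If $a$ and $b$ fix the same
point $v\in V_G$, then $d_G(a)$ and $d_G(b)$ are multiples of $v$, and so $a$ and
$b$ commute. Conversely, commuting nontrivial elements have the same fixed point.
Thus the centralizers of nontrivial elements are abelian, and they are exactly
the maximal abelian subgroups. The set $\A(G)$ of these subgroups, with the
conjugation action, is isomorphic to the singular part of $V_G$. In particular,
each of them is its own normalizer.

For $1\neq H\leq G$, the map $A\mapsto A\cap H$ identifies the singular part of
the $H$-set $\A(G)$ with $\A(H)$.

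Until the end of this section, $G\neq1$ is a separated group and
$\Delta=\Delta(\A(G))$.

\begin{Lemma}\label{local}
If $H\leq G$ is finitely generated, then $\pd_{k[H]}\Delta\leq1$. For every
subgroup $S\leq G$,
$$\Tor_1^{k[S]}(\D_k(S),\Delta)=0,\qquad H_2(S,\D_k(S))=0.$$
\end{Lemma}
\begin{proof}
Let $H\neq1$ be finitely generated. Both $\Delta$ and $\Delta(V_H)$ are sums of
$\Delta(\A(H))$ and a free $k[H]$-module. Apply Lemmas \ref{kielak} and
\ref{tree} to $X=V_H$. This gives the first assertion.

The stabilizers in $W$ of points of $X\setminus X'$ are free and abelian, hence
cyclic, and $H_1(C,\D_k(W))=0$ for a cyclic subgroup $C$. So \eqref{subset} and
\eqref{tor} give $\Tor_1^{k[H]}(\D_k(H),\Delta)=0$. The case of an arbitrary $S$
follows by passing to the direct limit.

Finally, $\D_k(S)$ is flat over $k[A]$ for every abelian $A\leq S$. Hence
$\Tor_2^{k[S]}(\D_k(S),k[\A(G)])=0$, and $H_2(S,\D_k(S))$ embeds in
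$\Tor_1^{k[S]}(\D_k(S),\Delta)$.
\end{proof}

\begin{Lemma}[{cf. \cite[Lemma 3.2]{IIKM}}]\label{closure}
For every finitely generated subgroup $1\neq H\leq G$ there are subgroups
$H\leq L\leq H'\leq G$ such that $H'$ is finitely generated and the map
$\D(G)\otimes_{\D(L)}V_L\to V_G$ is injective.
\end{Lemma}
\begin{proof}
Here $k=\Q$, and we omit extensions of scalars from the notation. The space $V_H$
has finite dimension, and $V_G$ is the direct limit of the spaces $V_{H'}$ over
finitely generated subgroups. Choose $H'\geq H$ so that $V_H\to V_{H'}$ and
$V_H\to V_G$ have the same kernel. Then the image $U$ of $V_H$ in $V_{H'}$ embeds
in $V_G$.

Let $L$ be the stabilizer of $0$ in the affine $H'$-space $X=V_{H'}/U$. It
contains $H$, and the image of $V_L$ in $V_{H'}$ is $U$. In view of the exact
sequence
$$0\to\Q[H']\otimes_{\Q[L]}I(L)\to I(H')\to\Delta(H'/L)\to0,$$
it is enough to show that $\Tor_1^{\Q[H']}(\D(H'),\Delta(H'/L))=0$.

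Apply Lemmas \ref{kielak} and \ref{tree} to $X$. The orbit $H'/L$ lies in $X'$.
By \eqref{subset}, the group $\Tor_1^{\Q[K]}(\D(K),\Delta(H'/L))$ is a sum of
groups $H_2(K_x,\D(K))$. These vanish by Lemma \ref{local}. Now use \eqref{tor}.
\end{proof}

The next lemma plays the role of \cite[Proposition 3.3]{IIKM}. We prove it by
applying Lemma \ref{tree} to a double.

\begin{Lemma}\label{double}
Let $L$ be as in Lemma \ref{closure}. For every right $k[G]$-module $M$, the map
$\Tor_1^{k[L]}(M,\Delta)\to\Tor_1^{k[G]}(M,\Delta)$ is injective.
\end{Lemma}
\begin{proof}
It is enough to prove that the map to $\Tor_1^{k[S]}(M,\Delta)$ is injective for
each finitely generated $S$ with $L\leq S\leq G$. A basis of $V_L$ extends to a
basis of $V_S$. In this basis $d_S$ becomes a derivation $d:S\to\D(S)^n$ with
$d(L)\subseteq\D(L)^n$.

Let $\tilde S=S_1*_LS_2$, where $S_1,S_2$ are copies of $S$. The folding map
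$\tilde S\epi S$ has free kernel, so $\D(\tilde S)$ exists by (D1). The two
copies of $d$ agree on $L$ and define a derivation
$$\tilde d:\tilde S\to\tilde X=\D(\tilde S)^n.$$
Choose $W,\varphi$ for $d$ by Lemma \ref{kielak}, and pull them back to
$\tilde W,\tilde\varphi$ along the folding map. We have $\tilde S=\tilde WS_i$,
so a transversal of $\tilde W$ can be chosen in either $S_i$. It follows that
$g\tilde d(h)$ is integral for all $g\in\tilde S$ and $h\in S_1\cup S_2$. Hence
all values of $\tilde d$ are integral. By Lemma \ref{tree},
$\Tor_2^{k[\tilde S]}(M,\Delta(\tilde X))=0$, where $\tilde S$ acts on $M$
through $S$. The Mayer--Vietoris sequence shows that
$$\Tor_1^{k[L]}(M,\Delta(\tilde X))\to
\bigoplus_{i=1,2}\Tor_1^{k[S_i]}(M,\Delta(\tilde X))$$
is injective.

The singular parts of $\tilde X$ for the actions of $L$ and $S_i$ are
$\A(L)\subseteq\A(S_i)$. Free summands do not affect $\Tor_1$. So each of the two
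components of this map is identified with
$$\Tor_1^{k[L]}(M,\Delta(\A(L)))\to\Tor_1^{k[S]}(M,\Delta(\A(S))),$$
which is therefore injective. For the same reason, the last map is identified
with $\Tor_1^{k[L]}(M,\Delta)\to\Tor_1^{k[S]}(M,\Delta)$.
\end{proof}

\begin{Proposition}\label{pd}
If $G$ is countable, then $\pd_{k[G]}\Delta\leq1$.
\end{Proposition}
\begin{proof}
The module $\Delta$ is countable. Take an exact sequence
$0\to Z\to C\to\Delta\to0$ with $C$ free of countable rank. Lemma \ref{local} and
passage to the direct limit give $\Tor_2^{k[G]}(-,\Delta)=0$, so $Z$ is flat. By
the theorem of Raynaud and Gruson \cite[II.2]{RG}, a countably generated flat
module $Z$ is projective if the map
$$\Big(\prod M_i\Big)\otimes_{k[G]}Z\to\prod(M_i\otimes_{k[G]}Z)$$
is injective for every family of right modules $M_i$.

Let $z$ lie in the kernel. The same map for $C$ is injective, so
$z\in\Tor_1^{k[G]}(\prod M_i,\Delta)$. Then $z$ is the image of an element
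$z'\in\Tor_1^{k[L]}(\prod M_i,\Delta)$ for some $L$ as in Lemma \ref{closure}. By
Lemma \ref{double}, $z'$ vanishes in each $\Tor_1^{k[L]}(M_i,\Delta)$. But $L$
lies in a finitely generated subgroup, so $Z$ is projective over $k[L]$. Hence
$(\prod M_i)\otimes_{k[L]}Z$ embeds in $\prod(M_i\otimes_{k[L]}Z)$, and $z'=0$.
\end{proof}

\begin{Proposition}\label{ext}
Let $G$ be countable and $k=\F$. Let $J$ be a $k[G]$-module whose dual
$J^*=\Hom_k(J,k)$ is torsion free. Then $\Ext^1_{k[G]}(\Delta,J)=0$.
\end{Proposition}
\begin{proof}
Write $D=\D_k(G)$ and take tensor products over $k[G]$. By Proposition \ref{pd},
after adding a free summand, there is an exact sequence
$0\to Z\to C\to\Delta\to0$ in which both $Z$ and $C$ are free with countable
bases. Let $Z_n$ and $C_m$ be the spans of the first $n$ and the first $m$ basis
elements. By Lemma \ref{local}, $D\otimes Z$ is a subspace of $D\otimes C$. Since
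$D\otimes C_m$ has finite dimension, there is $n(m)$ such that
\begin{equation}\label{bound}
(D\otimes Z)\cap(D\otimes C_m)\subseteq D\otimes Z_{n(m)}.
\end{equation}
We take $n(0)=0$.

We have to extend a given homomorphism $f:Z\to J$ to $C$. Call $g:C_m\to J$
{\it $n$-extendable} if some homomorphism $C\to J$ restricts to $g$ on $C_m$ and
to $f$ on $Z_n$. This condition involves only finitely many basis elements of
$C$. By linear duality, it holds if and only if the pair $(g,f|_{Z_n})$ is
annihilated by the kernel of
$$(J^*\otimes C_m)\oplus(J^*\otimes Z_n)\to J^*\otimes C.$$
The module $J^*$ embeds in a vector space over $D$. So \eqref{bound} shows that
this kernel is the same for all $n\geq n(m)$. Thus an $n(m)$-extendable map is
$n$-extendable for every $n$.

Start with the zero map $g_0$ on $C_0=0$. Suppose that $g_m:C_m\to J$ is
$n$-extendable for every $n$. Extend it to a map which agrees with $f$ on
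$Z_{n(m+1)}$, and let $g_{m+1}$ be the restriction of this map to $C_{m+1}$. Then
$g_{m+1}$ is again $n$-extendable for every $n$. The union of the maps $g_m$
extends $f$, because each $Z_n$ lies in some $C_m$.
\end{proof}

The long exact sequences of $0\to\Delta\to\bigoplus_A\F[G/A]\to\F\to0$ now give
the following.

\begin{Corollary}\label{relative}
Let $G\neq1$ be a countable separated group, and let $A$ run over representatives
of the conjugacy classes of its maximal abelian subgroups.
\begin{enumerate}
\item The map $\bigoplus_AH_n(A,\F)\to H_n(G,\F)$ is injective for $n=2$ and
bijective for $n\geq3$.
\item The map $H^2(G,\F)\to\prod_AH^2(A,\F)$ is surjective.
\item If $J$ is an $\F[G]$-module with torsion free dual, then the map
$H^2(G,J)\to\prod_AH^2(A,J)$ is injective.
\end{enumerate}
\end{Corollary}

\section{Unipotent modules and spaces}\label{unipotent}

\subsection{Unipotent actions}
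A $G$-module $M$ is called {\it unipotent} if it is the union of a continuous
ascending transfinite chain of submodules, starting with $0$, whose factors are
trivial modules $\F$. This class is closed under submodules, quotients,
extensions, direct limits, and tensor products over $\F$.

Over a finitely generated group $\langle h_1,\dots,h_r\rangle$, a unipotent
module is the union of its finite submodules. Indeed, by induction along the
chain, the elements $pm$ and $(h_i-1)m$ lie in a finite submodule $M'$, and then
$M'+\Z m$ is a finite submodule.

A {\it co-unipotent} module is the Pontryagin dual $B=M^\vee$ of a unipotent
module. It is an abelian pro-$p$ group on which $G$ acts by continuous
automorphisms. The group $G$ itself is always discrete.

\begin{Lemma}\label{lifting}
Let $H_2(\Gamma,\F)=0$, and let $B'\epi B$ be a continuous epimorphism of
co-unipotent $\Gamma$-modules. Then every derivation $\Gamma\to B$ lifts to $B'$.
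\end{Lemma}
\begin{proof}
The kernel is $M^\vee$ for a unipotent module $M$. Transfinite induction gives
$H_2(\Gamma,M)=0$, and so $H^2(\Gamma,M^\vee)=H_2(\Gamma,M)^\vee=0$.
\end{proof}

Let $G$ act by homeomorphisms on a nonempty profinite space $X$. We say that $X$
is a {\it unipotent $G$-space} if the module $C(X)$ of locally constant functions
$X\to\F$ is unipotent. Products of unipotent spaces, and their inverse limits
over directed sets, are unipotent. Over a finitely generated subgroup $H\leq G$,
the algebra $C(X)$ is the union of finite invariant subalgebras, so $X$ is an
inverse limit of finite $H$-sets. We do not require this for $G$ itself.

For $R=\F$ or $\Z_p$, put $R[[X]]=\varprojlim R[X_j]$, where $X_j$ runs over the
finite quotients of the space $X$. Then $\F[[X]]=C(X)^*$, and $\Z_p[[X]]$ is dual
to the module of locally constant functions $X\to\Q_p/\Z_p$. For a unipotent
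space both modules are co-unipotent.

\begin{Lemma}\label{affine}
A co-unipotent $G$-module $B$, with the affine action of any derivation, is a
unipotent $G$-space.
\end{Lemma}
\begin{proof}
For $b\in B$ and $f\in C(B)$ put $(\partial_bf)(x)=f(x+b)-f(x)$. Let $C_n$
consist of the functions killed by all products of $n+1$ such operators. These
are submodules. They exhaust $C(B)$, since every function factors through a
finite $p$-group. The formula
$(b_1,\dots,b_n)\mapsto\partial_{b_1}\cdots\partial_{b_n}f$ defines an
equivariant embedding of $C_n/C_{n-1}$ in the module of continuous multi-additive
maps $B^n\to\F$. This module is the $n$th tensor power of
$\Hom_{\rm cont}(B,\F)$, and so it is unipotent.
\end{proof}

\subsection{Generic spaces}
\begin{Definition}
Let $G$ be admissible. A unipotent $G$-space $X$ is {\it generic} if $R[[X]]$ is
a torsion free $R[G]$-module for both $R=\F$ and $R=\Z_p$.

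Let $G'\to G$ be a homomorphism of admissible groups. A continuous equivariant
map from a $G'$-space $X'$ to a $G$-space $X$ {\it reflects independence} if
elements of $\Z_p[[X']]^2$ are independent over $G'$ whenever their images in
$\Z_p[[X]]^2$ are independent over $G$.
\end{Definition}

\begin{Proposition}\label{step}
Let $G$ be admissible and let $X$ be a generic $G$-space.
\begin{enumerate}
\item For every unipotent $G$-space $Y$, the space $X\times Y$ is generic, and
its projection to $X$ reflects independence.
\item Put $P=\Z_p[[X]]$ and let $G'=P\rtimes G$ act on $P$ by affine maps. Then
$G'$ is admissible, $P\times X$ is a generic $G'$-space, and its projection to
$X$ reflects independence.
\end{enumerate}
\end{Proposition}
\begin{proof}
Since $\D_\Q(G)\subseteq\D_{\Q_p}(G)$, the group $G'$ is admissible by Lemma
\ref{semidirect}. The spaces are unipotent by Lemma \ref{affine}. To prove the
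rest of (1) and (2) together, consider $X'=P\times Y\times X$ and
$G'=P\rtimes G$, where $P=0$ in the first case and $Y$ is a point in the second.

It is enough to work over a finitely generated subgroup $H'\leq G'$. Let $H$ be
its image in $G$. Write $X$ and $Y$ as inverse limits of finite $H$-sets $X_j$
and $Y_j$. Put $P_j=0$ in the first case and $P_j=\Z_p[X_j]$ in the second. Then
$$R[[X']]=\varprojlim M_j,\qquad M_j=R[[P_j\times Y_j\times X]],$$
and $H'$ acts on $M_j$ through $H_j=P_j\rtimes H$. The ring $\D_k(H_j)$ exists by
(D1). As $H'$ is countable, there is an increasing sequence of indices, starting
at any given index, along which the kernels of $H'\to H_j$ have trivial
intersection. By Lemma \ref{limit}, it remains to prove two statements: $M_j$ is
torsion free over $H_j$, and elements $v_i\in M_j^2$ are independent over $H_j$
if their images $\bar v_i\in R[[X]]^2$ are independent over $H$.

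Let $U$ be the kernel of the action of $H$ on $X_j\times Y_j$, and let $S$ be its
transversal. Then $W=P_j\times U$ is a normal subgroup of finite index in $H_j$
with the same transversal. Write $P_j=\Z_p^r$ and $\Lambda=R[[X]]$. As a
$W$-module,
$$M_j=\bigoplus_{y\in Y_j}\Lambda[[t_1,\dots,t_r]].$$
Here $U$ acts on the coefficients, and $(\lambda_1,\dots,\lambda_r)\in P_j$ acts
as multiplication by $\prod(1+t_i)^{\lambda_i}$. These power series are linearly
independent over $k$, because $R[P_j]\to R[[P_j]]$ is injective. Hence the group
ring $\D_k(U)[P_j]$ embeds in the division ring
$$\mathcal E=\D_k(U)((t_1))\cdots((t_r)),$$
and $\D_k(W)\subseteq\mathcal E$ by (D2). The module $\Lambda$ embeds in
$V=\D_k(U)\otimes_{R[U]}\Lambda$. So $M_j$ embeds in a sum of copies of the
$\mathcal E$-space $V((t_1))\cdots((t_r))$. Thus $M_j$ is torsion free over $W$,
and by \eqref{index} also over $H_j$.

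If the elements $\bar v_i$ are independent over $H$, then the vectors
$s\bar v_i\in V^2$, $s\in S$, are linearly independent over $\D_k(U)$. Summation
over $Y_j$ sends $sv_i$ to a series in $V^2[[t_1,\dots,t_r]]$ with constant term
$s\bar v_i$. Series with linearly independent constant terms are linearly
independent over $\mathcal E$, as one sees by comparing lowest terms in one
variable at a time. So the elements $sv_i$ are independent over $W$, and the
elements $v_i$ are independent over $H_j$.
\end{proof}

\section{Main construction}\label{main}

Throughout this section $\Gamma$ is a countable group with $H_2(\Gamma,\F)=0$.

We define quotients $G_\xi=\Gamma/N_\xi$ and $G_\xi$-spaces $X_\xi$ by
transfinite induction. Let $G_0=1$ and let $X_0$ be a point. Suppose that there
are a unipotent $G_\xi$-space $Y_\xi$ and a derivation
$$d_\xi:\Gamma\to P_\xi=\Z_p[[X_\xi\times Y_\xi]]$$
which does not vanish on $N_\xi$. Then choose such a pair and set
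$$N_{\xi+1}={\rm Ker}\{\Gamma\to P_\xi\rtimes G_\xi\},\qquad
X_{\xi+1}=P_\xi\times X_\xi\times Y_\xi,$$
where the homomorphism is $g\mapsto(d_\xi(g),gN_\xi)$. If there is no such pair,
we stop. For a limit ordinal $\lambda$ set $N_\lambda=\bigcap_{\xi<\lambda}N_\xi$
and $X_\lambda=\varprojlim X_\xi$.

The subgroups $N_\xi$ strictly decrease, so the process stops at a countable
ordinal. Denote the final objects by $N$, $G=\Gamma/N$ and $X$.

\begin{Lemma}\label{tower}
Each $G_\xi$ is admissible and each $X_\xi$ is generic. For $\eta<\xi$, the
projection $X_\xi\to X_\eta\times Y_\eta$ is surjective and reflects
independence.
\end{Lemma}
\begin{proof}
A successor step follows from the two parts of Proposition \ref{step} and
restriction to the subgroup $G_{\xi+1}\leq P_\xi\rtimes G_\xi$. At a limit
ordinal $\lambda$, the group $G_\lambda$ embeds in the product of the preceding
groups, and $R[[X_\lambda]]=\varprojlim R[[X_\xi]]$. Apply Lemma \ref{limit}
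along a cofinal sequence in $\lambda$. Surjectivity follows from compactness.
\end{proof}

\begin{Lemma}\label{maximal}
Every derivation from $\Gamma$ to a co-unipotent $G$-module $B$ vanishes on $N$.
\end{Lemma}
\begin{proof}
With its linear action, $B$ is a unipotent $G$-space. By Lemma \ref{lifting}, the
derivation lifts along the epimorphism $\Z_p[[X\times B]]\epi B$ given by
$(x,b)\mapsto b$. The lift vanishes on $N$, since the process has stopped.
\end{proof}

\begin{Lemma}\label{separated}
The group $G$ is separated.
\end{Lemma}
\begin{proof}
Let $a,b\in\Gamma$ and $[a,b]\notin N$. Then $[a,b]\in N_\xi\setminus N_{\xi+1}$
for some $\xi$, so $d_\xi([a,b])\neq0$. The group $N_\xi/N_{\xi+1}$ is abelian,
and we may assume that $a\notin N_\xi$. Take a point $x\in X_\xi\times Y_\xi$ and
consider the derivation
$$\delta:\Gamma\to P_\xi^2,\qquad\delta(g)=(d_\xi(g),(g-1)x).$$
We claim that $\delta(a)$ and $\delta(b)$ are independent over $G_\xi$.

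The module $P_\xi$ is torsion free by Proposition \ref{step}(1), so we can
compute in $\D_{\Q_p}(G_\xi)\otimes P_\xi$. Here $\delta(a)\neq0$. If
$\delta(b)=\lambda\delta(a)$, then the second coordinate gives
$\lambda=(b-1)(a-1)^{-1}$. Put $v=(a-1)^{-1}d_\xi(a)$. The equality
$d_\xi(g)=(g-1)v$ now holds for $g=a,b$, and so for $g=[a,b]$. But $[a,b]$ acts
trivially. Hence $d_\xi([a,b])=0$, a contradiction.

By Lemma \ref{lifting}, $\delta$ lifts to a derivation
$\tilde\delta:\Gamma\to\Z_p[[X]]^2$. It factors through $G$ by Lemma
\ref{maximal}. By Lemma \ref{tower}, $\tilde\delta(a)$ and $\tilde\delta(b)$ are
independent over $G$. It remains to restrict scalars from $\D_{\Q_p}(G)$ to
$\D_\Q(G)$.
\end{proof}

Below we use that $H_n(A,\F)=\Lambda^n(A/pA)$ for a torsion free abelian group
$A$ \cite[V.6.4]{Brown}.

\begin{Lemma}\label{dies}
If $H_2(G,\F)\neq0$, then the inclusion of constants $\F\to C(X)$ is not
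injective on $H^2(G,-)$.
\end{Lemma}
\begin{proof}
The dual of $C(X)$ is torsion free. By Corollary \ref{relative}(3), it is enough
to find a nonzero class $c\in H^2(G,\F)$ which vanishes in $H^2(A,C(X))$ for
every maximal abelian subgroup $A$. If $\dim A/pA\leq1$ for all such $A$, then
any nonzero class has this property.

Suppose that $\dim A/pA\geq2$ for some $A$. There is $\xi$ such that the image of
$A$ is trivial in $G_\xi$ and nontrivial in $G_{\xi+1}$. Then $A$ acts on the
quotient space $P_\xi$ of $X$ by translations, through a nonzero homomorphism
$A\to P_\xi$. Take a finite continuous quotient group $\bar P$ of $P_\xi$ in
which the image $\bar A$ is nonzero, and a nonzero homomorphism
$\chi:\bar A\to\F$. A choice of coset representatives gives a function
$f:\bar P\to\F$ such that
$$f(y-a)=f(y)+\chi(a),\qquad y\in\bar P,\ a\in\bar A.$$
Pulling $f$ back to $X$, we see that the nonzero class $\chi\in H^1(A,\F)$
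vanishes in $H^1(A,C(X))$.

Let $\chi'\in H^1(A,\F)$ be linearly independent of $\chi$. Then $\chi\cup\chi'$
is nonzero and vanishes in $H^2(A,C(X))$. By Corollary \ref{relative}(2), there
is a class $c$ which restricts to $\chi\cup\chi'$ on $A$, and to zero on the
maximal abelian subgroups not conjugate to $A$.
\end{proof}

\begin{Theorem}\label{countable}
We have $N=[N,\Gamma]N^p$ and $H_n(G,\F)=0$ for $n\geq2$. Moreover,
$\dim A/pA\leq1$ for every maximal abelian subgroup $A\leq G$.
\end{Theorem}
\begin{proof}
Suppose that $H_2(G,\F)\neq0$. By Lemma \ref{dies}, there is a derivation
$G\to C(X)/\F$ which does not lift to a derivation $G\to C(X)$. Since
$H^2(\Gamma,\F)=0$, it lifts to a derivation $b:\Gamma\to C(X)$. The values of
$b$ on $N$ are constant functions. They are not all zero, because $b$ does not
factor through $G$.

Consider the $\Gamma$-module
$$M=C(X)\oplus\F e,\qquad ge=e+b(g).$$
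Its quotient by the constants is a unipotent $G$-module. So
$$B=\{\psi\in M^*\mid\psi(1)=0\}$$
is a co-unipotent $G$-module. Choose $\psi_0\in M^*$ with $\psi_0(1)=1$. Then
$g\mapsto g\psi_0-\psi_0$ is a derivation $\Gamma\to B$. For $g\in N$ we have
$$(g\psi_0-\psi_0)(e)=b(g^{-1}).$$
Hence this derivation does not vanish on $N$, which contradicts Lemma
\ref{maximal}.

Thus $H_2(G,\F)=0$. If $G\neq1$, then Corollary \ref{relative}(1) gives
$\Lambda^2(A/pA)=0$ for all maximal abelian subgroups $A$, and then
$H_n(G,\F)=0$ for $n\geq3$. Finally, consider the exact sequence
$$0=H_2(G,\F)\to N/[N,\Gamma]N^p\to H_1(\Gamma,\F).$$
The last map is zero by Lemma \ref{maximal} for the trivial module $\F$. Hence
$N=[N,\Gamma]N^p$.
\end{proof}

\section{$H\mathbb Z/p$-localization of a free group}\label{localization}

\begin{proof}[Proof of Theorem B]
First let $\Gamma$ be countable. The equality $N=[N,\Gamma]N^p$ implies that
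$N\leq\gamma_\alpha(\Gamma)$ for all $\alpha$. So $N=1$ and $\Gamma=G$. This
group is separated, and all assertions follow from Theorem \ref{countable}.

In general, every countable subgroup $\Gamma_0\leq\Gamma$ lies in a countable
subgroup with trivial $H_2(-,\F)$. Indeed, choose countable subgroups
$\Gamma_0\leq\Gamma_1\leq\dots$ such that the maps
$H_2(\Gamma_i,\F)\to H_2(\Gamma_{i+1},\F)$ are zero, and take their union.
Subgroups of $\Gamma$ are transfinitely $p$-nilpotent. Therefore $\Gamma$ is a
directed union of countable groups with properties (1)--(3). Each of these
properties passes to directed unions.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $X$ be connected with $H_n(X,\F)=0$ for $n\geq2$, and put $\pi=\pi_1X$. The
maps
$$H_2(X,\F)\to H_2(\pi,\F)\to H_2(E\pi,\F)$$
are surjective. So Theorem B applies to $E\pi$, and $X\to K(E\pi,1)$ is a mod $p$
homology equivalence. The classifying space of a local group is a local space
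\cite[Theorem 5.5]{B75}. Hence this map is the localization of $X$.
\end{proof}

\begin{Corollary}
Let a connected space $X$ have a connected regular covering $X'$ of finite
$p$-power degree such that $H_n(X',\F)=0$ for $n\geq2$. Then $X_{H\Z/p}$ is
aspherical. In particular, this holds for the classifying space of a free product
of finitely many finite $p$-groups.
\end{Corollary}
\begin{proof}
Let $P$ be the group of the covering. The space $K(P,1)$ is local, so the map
$X\to K(P,1)$ extends to $X_{H\Z/p}$. The homotopy fibre $Y$ of this extension is
local, and it is a covering of $X_{H\Z/p}$. The module $\F[P]$ has a finite
filtration with trivial factors, so $X'\to Y$ is a mod $p$ homology equivalence.
Thus $Y\simeq X'_{H\Z/p}$ is aspherical.
\end{proof}

\begin{proof}[Proof of Corollary C]
The centralizer $A$ of a nontrivial element of $EF$ is an equalizer of two
endomorphisms of a local group, so it is local. Hence $A\neq pA$, and
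$\dim A/pA=1$ by Theorem B. A generator of $A/pA$ gives an $H\Z/p$-map $\Z\to A$.
Therefore $A\cong E\Z=\Z_p$.

Write $\gamma_\alpha=\gamma_\alpha(EF)$. If $F$ has finite rank, then
$EF/\gamma_\omega=\hat F_p$ \cite[\S3]{B77} and $H_2(\hat F_p,\F)\neq0$
\cite{IM18}. So $EF$ is nonabelian and $\gamma_\omega\neq1$. For infinite rank
the same follows by a retraction.

Two nontrivial normal subgroups of $EF$ cannot commute. Otherwise, by Theorem
B(3), each of them would be abelian, and its centralizer would be a normal
abelian subgroup equal to its own normalizer. On the other hand, the usual
induction with the three subgroups lemma gives
$[\gamma_\alpha,\gamma_n]\leq\gamma_{\alpha+n}$ for finite $n$, and so
$$[\gamma_\alpha,\gamma_\omega]\leq\gamma_{\alpha+\omega}.$$
Thus $\gamma_\alpha\neq1$ implies $\gamma_{\alpha+\omega}\neq1$. It follows that
the length is a nonzero multiple of $\omega^2$.
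\end{proof}

\section{Concluding remarks}

\begin{Remark}
The group $EF$ contains $\Z^n$ for every $n$ when $F\neq1$, so its homological
dimension is infinite. However, abelian subgroups are the only reason for this.
Every finitely generated subgroup of $EF$ is separated. Lemma \ref{local} and
passage to the direct limit show that the module $\Delta(\A(EF))$ has flat
dimension $\leq1$. Hence, for every $\F[EF]$-module $M$,
$$H_n(EF,M)\cong\bigoplus_AH_n(A,M),\qquad n\geq3,$$
where $A\cong\Z_p$ runs over the conjugacy classes of centralizers of nontrivial
elements. This is the formula obtained for the free pro-$p$ group in
\cite[Theorem C]{IIKM}.
\end{Remark}

We end with two questions which our method leaves open. The construction of
section \ref{main} does not bound the lengths of the unipotent modules that it
uses, and so it does not give the exact $H\Z/p$-length of a free group. Also, the
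condition $H_2(\Gamma,\F)=0$ is essential for Lemma \ref{lifting}. It would be
interesting to know whether the $H\Z/p$-localization of a closed orientable
surface of genus $\geq2$ is aspherical.

\end{document}
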